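\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\T}{\mathsf T}
\newcommand{\cM}{\mathcal M}

\begin{document}

\title{{\bf Weak Markov type, maximal inequalities,\\ and threshold embeddings}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that weak Markov type $p$, Markov type $p$ and maximal Markov type $p$ are the same
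property of a metric space, for every $p\ge1$, and that the three constants agree up to a
universal factor. Hence a space that threshold-embeds into \emph{any} metric space of Markov
type $p$ has maximal Markov type $p$. Ding, Lee, and Peres obtained Markov type $p$ when the
target is a $p$-uniformly smooth Banach space. Our results come from a Burkholder inequality
for reversible Markov chains in metric spaces, with constants of optimal order.
We also settle the three problems of Ding, Lee, and Peres related to Kwapie\'n's theorem.
In particular, contrary to their conjecture, some subset of a Banach space of cotype 2 has
Markov type 2 and does not threshold-embed into Hilbert space.
\end{abstract}

\section{Introduction}

Our subject is Ball's Markov type \cite{Ball92}, together with two variants introduced by
Naor, Peres, Schramm, and Sheffield \cite{NPSS06}. A \emph{reversible walk} in a metric space
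$(X,d)$ is a process $Z_s=f(\xi_s)$, where $\{\xi_s\}_{s\ge0}$ is a stationary reversible Markov
chain on a finite set $\Omega$ and $f:\Omega\to X$. Metric spaces have at least two points, and
$C$ denotes a universal constant whose value may change from line to line.

\begin{definition}
Let $p\in[1,\infty)$. The constants $M_p^w(X)$, $M_p(X)$ and $M_p^*(X)$ are the least
$M\in[0,\infty]$ for which, respectively, the quantity
$$
\sup_{\tau>0}\tau^p\,\pr\big(d(Z_0,Z_t)\ge\tau\big),\qquad \E\,d(Z_0,Z_t)^p,\qquad
\E\max_{s\le t}d(Z_0,Z_s)^p
$$
is at most $M^p\,t\,\E\,d(Z_0,Z_1)^p$ for every reversible walk in $X$ and every $t\ge1$.
If the constant is finite, $X$ has \emph{weak Markov type $p$}, \emph{Markov type $p$}, or
\emph{maximal Markov type $p$}, respectively.
\end{definition}

Clearly $M_p^w\le M_p\le M_p^*$. A walk that alternates between two points shows that $M_p^w\ge1$.
It was proved in \cite{NPSS06} that $p$-uniformly smooth Banach spaces have Markov type $p$, and
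that planar graphs and doubling spaces have weak Markov type 2. Ding, Lee, and Peres \cite{DLP13}
later removed the word ``weak'' from the second result, using the following notion.

\medskip\noindent
{\bf Threshold embeddings.}
A space $X$ \emph{$K$-threshold-embeds} into $Y$ if for each $\tau>0$ there is a non-constant
Lipschitz map $\f_\tau:X\to Y$ with
$$
d_Y(\f_\tau(x),\f_\tau(y))\ge \frac{\tau}{K}\,\|\f_\tau\|_{\Lip}
\qquad\text{whenever } d_X(x,y)\ge\tau .
$$
The main theorem of \cite{DLP13} says that if $Y$ is a $p$-uniformly smooth Banach space, then
such an $X$ has Markov type $p$. Its proof uses martingales in $Y$, and so depends on the linear
structure of the target. We show that the target needs nothing beyond the property that is to be
transferred.

\begin{theorem}\label{thm:threshold}
Let $p\in[1,\infty)$ and let $X,Y$ be arbitrary metric spaces. If $X$ $K$-threshold-embeds into
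$Y$, then
$$
M_p(X)\le M_p^*(X)\le C K\,M_p^w(Y)\le CK\,M_p(Y).
$$
\end{theorem}

The linear dependence on $K$ cannot be improved (Remark~\ref{rem:sharp}). New targets include the
Alexandrov spaces of non-negative curvature, which have Markov type 2 by \cite{Ohta09}.
Behind Theorem~\ref{thm:threshold} is a statement that involves no embedding.

\begin{theorem}\label{thm:equiv}
For every metric space $X$ and every $p\in[1,\infty)$, we have $M_p^*(X)\le C M_p^w(X)$.
Thus weak Markov type $p$, Markov type $p$ and maximal Markov type $p$ are equivalent.
\end{theorem}

Whether Markov type implies its maximal version was left open in \cite[\S8]{NPSS06}; see also
Gwynne and Hutchcroft \cite[\S2.2]{GH20}, who extract the maximal inequality for planar graphs
from the proof in \cite{DLP13}.

\medskip\noindent
{\bf Higher moments and weaker hypotheses.}
Theorem~\ref{thm:equiv} is the case $q=p$ of the following analog of Burkholder's inequality.
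Here $\|\cdot\|_q$ is the $L_q$ norm of a random variable.

\begin{theorem}\label{thm:burk}
Let $p,q\in[1,\infty)$ and let $X$ have weak Markov type $p$. For every reversible walk in $X$ and
every $t\ge1$,
$$
\Big\|\max_{s\le t}d(Z_0,Z_s)\Big\|_q\le C M_p^w(X)\Big(1+\frac qp\Big)^{1-1/p}
\bigg\|\Big(\sum_{s=1}^t d(Z_{s-1},Z_s)^p\Big)^{1/p}\bigg\|_q .
$$
\end{theorem}

For $p\le2$ the growth in $q$ is optimal, already on the real line. Taking $p=2$, we see that
walks with bounded steps have sub-Gaussian displacement in every space of Markov type 2. Taking
$q\le p$ gives $M_q^*(X)\le CM_p^w(X)$. For uniformly smooth Banach spaces, higher moments were
bounded in \cite[\S4]{NPSS06}.

One does not even need a tail estimate as input. A bound on the median, or on any fixed quantile,
is enough.

\begin{theorem}\label{thm:quantile}
Let $p,W\in[1,\infty)$ and $\delta\in(0,1]$. Suppose that for every reversible walk in $X$ and
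every $t\ge1$,
\begin{equation}\label{eq:quantile}
\pr\Big(d(Z_0,Z_t)^p\le W^p\,t\,\E\,d(Z_0,Z_1)^p\Big)\ge\delta .
\end{equation}
Then $M_p^*(X)\le CpW/\delta$.
\end{theorem}

\medskip\noindent
{\bf Doubling spaces and excluded minors.}
As in \cite{DLP13}, a space is \emph{$\lambda$-doubling} if each bounded subset is a union of at
most $\lambda$ sets of at most half its diameter. For the three classes below, the bounds on $M_2$
in \cite{DLP13} are $O(\log\lambda)$, $O(h^2)$ and $O(\log g)$.

\begin{cor}\label{cor:classes}
Let $\lambda,g\ge2$ and $h\ge3$ be integers.
\begin{enumerate}
\item If $X$ is $\lambda$-doubling, then $M_2^*(X)\le C\sqrt{\log\lambda}$.
\item If $X$ is the metric of a finite weighted graph with no $K_h$ minor, then
$M_2^*(X)\le C\sqrt{\log h}$.
\item If $X$ is the metric of a finite weighted graph of orientable genus $g$, then
$M_2^*(X)\le C\sqrt{\log g}$.
\end{enumerate}
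Each bound has the optimal order, even for $M_2$.
\end{cor}

The last two parts rest on the partitions of Conroy and Filtser \cite{CF25}. The square roots come
from using $L_r$ with large $r$ as the target. For $M_2$ in place of $M_2^*$, this choice could
also be combined with the theorem of \cite{DLP13}.

\medskip\noindent
{\bf Cotype and Kwapie\'n's theorem.}
The cotype 2 constant $C_2(E)$ of a Banach space $E$ is the least $c$ such that
$\sum_j\|x_j\|^2\le c^2\,\E\|\sum_j\sigma_jx_j\|^2$ for all finite sequences in $E$, where the
$\sigma_j$ are independent uniform signs. By Kwapie\'n's theorem, type 2 and cotype 2 together
characterize Hilbert space up to isomorphism. As a non-linear counterpart,
\cite[Conjecture 1.12]{DLP13} proposes that a subset of a space of cotype 2 threshold-embeds into
Hilbert space as soon as it has Markov type 2. This is false.

\begin{theorem}\label{thm:counter}
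There are a Banach space $E$ of cotype 2 and a subset $X\subseteq E$ that has Markov type $p$ for
every $p<\infty$, but does not threshold-embed into any reflexive Banach space.
\end{theorem}

Spaces of cotype 2, and hence their subsets, have metric cotype 2 in the sense of Mendel and Naor
\cite{MN08}. So the answer to \cite[Question 1.13]{DLP13}, which asks whether Markov type 2 and
metric cotype 2 force a threshold embedding into Hilbert space, is also negative. A related recent
preprint \cite{Univ26} constructs a space of finite cotype into which all separable metric spaces
embed uniformly and coarsely. Theorem~\ref{thm:counter} requires cotype 2 and control of the Markov
type of the image, and our proof does not use that construction.

The remaining problem, \cite[Question 1.14]{DLP13}, has a positive answer.

\begin{theorem}\label{thm:cotype}
A metric space that threshold-embeds into Hilbert space has metric cotype 2.
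\end{theorem}

This applies to planar graphs and to doubling spaces, for which the question appears in
\cite[\S4]{Naor12}. Our argument gives no bound on the scaling parameter in the definition of
metric cotype.

\subsection{Outline of our approach}

As in \cite{DLP13}, we aim for a good-$\lambda$ inequality of the kind surveyed in \cite{Burk73}.
For martingales, such inequalities are proved by starting and stopping the process at suitable
times. A stationary reversible chain does not survive these operations, and in a metric space
there is no martingale to pass to.

We therefore work with the measures on finite paths of the form
$$
\mu(x_0,\dots,x_n)=a(x_0)\,Q(x_0,x_1)\cdots Q(x_{n-1},x_n)\,a(x_n),
$$
where $Q$ is symmetric. Weak Markov type controls the distance between the endpoints under every
such measure, and the class is closed under two operations. One may multiply $\mu$ by
$\exp(-z\sum_i d(x_{i-1},x_i)^p)$, which replaces stopping. One may also trim the path by the same
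rule at both ends, which replaces starting. Finally, the freedom to choose $a$ turns a bound on the
endpoints into a bound on the whole path (Lemma~\ref{lem:net}).

Section~\ref{sec:paths} develops these ideas, and Section~\ref{sec:markov} deduces
Theorems~\ref{thm:threshold}--\ref{thm:quantile} and Corollary~\ref{cor:classes}.
Section~\ref{sec:kwapien} is independent of both and proves Theorems~\ref{thm:counter}
and~\ref{thm:cotype}.

\section{Distributional inequalities for reversible paths}\label{sec:paths}

Fix $p\in[1,\infty)$. Let $\Omega$ be a finite set, let $f:\Omega\to X$, and abbreviate
$d(f(x),f(y))$ to $d(x,y)$. A \emph{path} is a sequence $\gamma=(x_0,\dots,x_n)$ in $\Omega$ with
$n\ge0$. We set
$$
D(\gamma)=d(x_0,x_n),\qquad R(\gamma)=\max_{i,j}d(x_i,x_j),\qquad
S(\gamma)=\sum_{i=1}^n d(x_{i-1},x_i)^p .
$$

\subsection{Path measures}

A \emph{kernel} is a symmetric $\Omega\times\Omega$ matrix $Q$ with non-negative entries and
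operator norm less than 1. Both $I-Q$ and $G=(I-Q)^{-1}=\sum_{n\ge0}Q^n$ are then positive
definite. Write $Q(\gamma)=\prod_{i=1}^nQ(x_{i-1},x_i)$. For $a:\Omega\to[0,\infty)$, define the
\emph{path measure}
$$
\mu_{Q,a}(\gamma)=a(x_0)\,Q(\gamma)\,a(x_n).
$$
The paths from $x$ to $y$ have total mass $a(x)G(x,y)a(y)$. Put $u=Ga$. Summing over the endpoints,
or splitting each path at each of its steps, gives
\begin{equation}\label{eq:mass}
|\mu_{Q,a}|=\langle a,Ga\rangle,\qquad
\int S\,d\mu_{Q,a}=\sum_{x,y}u(x)Q(x,y)u(y)\,d(x,y)^p ,
\end{equation}
where $|\mu|$ denotes total mass.

The first lemma links path measures to Markov type. It is a version of the resolvent formulation
of Markov type in \cite{Ball92}.

\begin{lemma}\label{lem:ends}
Suppose that $a>0$ everywhere and that $\mu=\mu_{Q,a}$ has mass 1. There are a reversible walk
$\{Z_s\}$ in $X$ and an independent geometric time $T\ge0$ such that $d(Z_0,Z_T)$ has the law of $D$
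under $\mu$, and $\E T\cdot\E\,d(Z_0,Z_1)^p=\int S\,d\mu$.
\end{lemma}

\begin{proof}
Let $u=Ga$ and $\pi(x)=a(x)u(x)$, so that $\pi$ is a positive probability vector. Put
$U=\diag(u)$, $\Pi=\diag(\pi)$ and
$$
\mathcal L=U(I-Q)U-\Pi .
$$
This matrix is symmetric and its off-diagonal entries are $-u(x)Q(x,y)u(y)$. Its row sums vanish
because $(I-Q)u=a$. So for small $\e>0$, the matrix $P=I-\e\Pi^{-1}\mathcal L$ is stochastic and
reversible with respect to $\pi$. Let $\{\xi_s\}$ be the corresponding stationary chain, let
$Z_s=f(\xi_s)$, and let $T$ be geometric on $\{0,1,\dots\}$ with mean $1/\e$.
By \eqref{eq:mass}, $\E\,d(Z_0,Z_1)^p=\e\int S\,d\mu$. Moreover,
$$
\E[P^T]=\big(I+\e^{-1}(I-P)\big)^{-1}=(\Pi+\mathcal L)^{-1}\Pi=U^{-1}GU^{-1}\Pi .
$$
The law of $(\xi_0,\xi_T)$ is therefore given by the matrix $\Pi U^{-1}GU^{-1}\Pi$, whose entries
are $a(x)G(x,y)a(y)$.
\end{proof}

For $z>0$, define the \emph{damped kernel} $Q_z(x,y)=Q(x,y)e^{-z\,d(x,y)^p}$. It is a kernel because
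$0\le Q_z\le Q$ entrywise, and $\mu_{Q_z,a}=e^{-zS}\mu_{Q,a}$. The point of the next bound is that
it is relative to the damped mass, and holds for every $a$.

\begin{lemma}\label{lem:damp}
For all $a\ge0$ and $z>0$, we have $\int S\,d\mu_{Q_z,a}\le|\mu_{Q_z,a}|/z$.
\end{lemma}

\begin{proof}
Let $u=(I-Q_z)^{-1}a\ge0$. Since $I-Q$ is positive definite and $e^s-1\ge s$,
$$
|\mu_{Q_z,a}|=\langle u,(I-Q_z)u\rangle\ge\langle u,(Q-Q_z)u\rangle
\ge z\sum_{x,y}u(x)Q_z(x,y)u(y)\,d(x,y)^p .
$$
Now use \eqref{eq:mass}.
\end{proof}

\subsection{From endpoints to whole paths}

Given $\lambda>0$, we build a net along a path greedily. Index $0$ is \emph{selected}, and $i\ge1$
is selected if $d(x_i,x_j)>2\lambda$ for all selected $j<i$. Let $N_\lambda(\gamma)$ be the number
of selected indices. The following second moment argument is the key step.

\begin{lemma}\label{lem:net}
Let $Q$ be a kernel and $\delta>0$. Suppose that $\mu_{Q,b}(D\le\lambda)\ge\delta|\mu_{Q,b}|$ for
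every strictly positive $b$. Then for every $a\ge0$,
$$
\int N_\lambda\,d\mu_{Q,a}\le|\mu_{Q,a}|/\delta .
$$
\end{lemma}

\begin{proof}
By continuity, the hypothesis holds for all $b\ge0$. Let $b(x)$ be the sum of $a(\alpha_0)Q(\alpha)$
over all paths $\alpha$ that end at $x$ and whose last index is selected. Here $\alpha_0$ is the
first point of $\alpha$. The sum is finite, being at most $(Ga)(x)$. Whether $i$ is selected depends
only on $x_0,\dots,x_i$. Splitting paths at a selected index therefore gives
\begin{equation}\label{eq:split}
b(x)G(x,y)=\sum_{\gamma\text{ ending at }y}a(x_0)Q(\gamma)\cdot\#\{i\text{ selected}:x_i=x\}.
\end{equation}
Multiplying by $a(y)$ and summing over $x$ and $y$ shows that
$\int N_\lambda\,d\mu_{Q,a}=\langle b,Ga\rangle$.

Any path has at most one selected index $i$ with $d(x_i,y)\le\lambda$. Hence \eqref{eq:split} also
yields
$$
\sum_{x:\,d(x,y)\le\lambda}b(x)G(x,y)\le(Ga)(y).
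$$
Multiply by $b(y)$, sum over $y$, and apply the hypothesis to $b$. This gives
$$
\delta\langle b,Gb\rangle\le\mu_{Q,b}(D\le\lambda)\le\langle b,Ga\rangle .
$$
As $G$ is positive definite, the Cauchy--Schwarz inequality implies
$$
\langle b,Ga\rangle^2\le\langle a,Ga\rangle\langle b,Gb\rangle
\le\delta^{-1}\langle a,Ga\rangle\langle b,Ga\rangle ,
$$
and the lemma follows.
\end{proof}

For $A,L\ge1$, we say that $X$ is \emph{$(A,L)$-confining} if for all $\Omega$ and $f$, all kernels
$Q$, all $a\ge0$ and all $z>0$,
\begin{equation}\label{eq:confine}
\mu_{Q_z,a}\big(R>Az^{-1/p}\big)\le e^{-L}\,|\mu_{Q_z,a}| .
\end{equation}

\begin{lemma}\label{lem:confine}
\begin{enumerate}
\item[(i)] If $W=M_p^w(X)<\infty$, then $X$ is $(8eW,p)$-confining.
\item[(ii)] Under the hypothesis of Theorem~\ref{thm:quantile}, $X$ is $(240W/\delta,1)$-confining.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $Q$ and $z$. Let $b>0$ be scaled so that $|\mu_{Q_z,b}|=1$, and apply Lemma~\ref{lem:ends} to
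this measure. By Lemma~\ref{lem:damp}, the resulting walk satisfies
\begin{equation}\label{eq:energy}
\E T\cdot\E\,d(Z_0,Z_1)^p\le1/z .
\end{equation}
Write $\nu=\mu_{Q_z,a}$ for the measure in \eqref{eq:confine}.

(i) Put $\lambda=2eWz^{-1/p}$ and $\eta=(2e)^{-p}$. Conditioning on $T$ and using
\eqref{eq:energy}, we get $\mu_{Q_z,b}(D>\lambda)\le W^p/(z\lambda^p)=\eta$. Lemma~\ref{lem:net}
gives
$$
\nu(N_\lambda\ge2)\le\int(N_\lambda-1)\,d\nu\le\frac{\eta}{1-\eta}\,|\nu|\le e^{-p}|\nu| .
$$
If $N_\lambda=1$, then the path stays within $2\lambda$ of $x_0$, so $R\le4\lambda$.

(ii) Put $\lambda=2Wz^{-1/p}$. With probability at least $1/2$ we have $T\le2\,\E T$. So
\eqref{eq:quantile} and \eqref{eq:energy} give $\mu_{Q_z,b}(D\le\lambda)\ge\delta/2$.
By Lemmas~\ref{lem:net} and~\ref{lem:damp}, outside a set of $\nu$-measure at most $|\nu|/3$ we have
both $N_\lambda\le12/\delta$ and $S\le6/z$.

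Each point of a path is within $2\lambda$ of a point selected no later, and each step has length at
most $S^{1/p}$. So each selected point after the first is within $2\lambda+S^{1/p}$ of an earlier
one. Outside the exceptional set, it follows that
$$
R\le2N_\lambda\big(2\lambda+S^{1/p}\big)\le\frac{24}{\delta}(4W+6)z^{-1/p}
\le\frac{240W}{\delta}z^{-1/p}. \qedhere
$$
\end{proof}

\subsection{A good-$\lambda$ inequality}

Let $r>0$ and let $\gamma=(x_0,\dots,x_n)$ satisfy $R(\gamma)>r$. Let $i$ be the least index with
$R(x_0,\dots,x_i)>r$, and let $j$ be the greatest index with $R(x_j,\dots,x_n)>r$. If $i\le j$,
define the \emph{trimmed path}
$$
\T_r\gamma=(x_i,\dots,x_j).
$$
If $i>j$ or $R(\gamma)\le r$, then $\T_r\gamma$ is undefined. The next lemma is a first-entrance,
last-exit decomposition.

\begin{lemma}\label{lem:trim}
Restrict $\mu_{Q,a}$ to the domain of $\T_r$. Its image under $\T_r$ is $\mu_{Q,b}$ for some $b\ge0$.
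\end{lemma}

\begin{proof}
Call a path \emph{minimal} if it has $R>r$, while every proper initial segment has $R\le r$. Let
$b(x)$ be the sum of $a(\alpha_0)Q(\alpha)$ over the minimal paths $\alpha$ ending at $x$.
Let $\omega$ be a path from $x$ to $y$. Then $\T_r\gamma=\omega$ exactly when $\gamma$ consists of a
minimal path $\alpha$ ending at $x$, then $\omega$, then the reversal of a minimal path $\beta$
ending at $y$. The pair $(\alpha,\beta)$ is determined by $\gamma$. Since $Q$ is symmetric, $\gamma$
has mass $a(\alpha_0)Q(\alpha)\,Q(\omega)\,Q(\beta)a(\beta_0)$. The sum over $\alpha$ and $\beta$ is
$b(x)Q(\omega)b(y)$.
\end{proof}

\begin{prop}\label{prop:good}
Let $X$ be $(A,L)$-confining, let $q\ge1$, and put $B=(12A+7)(1+q/L)^{1-1/p}$. Every path measure
$\mu$ satisfies
\begin{equation}\label{eq:good}
\mu\big(R>3\tau,\ S^{1/p}\le\tau/B\big)\le e^{-2q}\,\mu(R>\tau)\qquad(\tau>0).
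\end{equation}
Consequently $\int R^q\,d\mu\le(6B)^q\int S^{q/p}\,d\mu$.
\end{prop}

\begin{proof}
Let $\mu=\mu_{Q,a}$, and set
$$
\theta=\tau/B,\qquad z=q/\theta^p,\qquad r=Az^{-1/p},\qquad k=\lceil3q/L\rceil .
$$
Define $\gamma_0=\T_\tau\gamma$ and $\gamma_{m+1}=\T_r\gamma_m$. Let $\mathcal E_m$ be the set of
$\gamma$ for which $\gamma_m$ is defined, and let $\nu=e^{-zS}\mu=\mu_{Q_z,a}$.

By Lemma~\ref{lem:trim} and induction, the image of $\nu|_{\mathcal E_m}$ under
$\gamma\mapsto\gamma_m$ has the form $\mu_{Q_z,b_m}$. On $\mathcal E_{m+1}$ we have $R(\gamma_m)>r$,
so \eqref{eq:confine} gives $\nu(\mathcal E_{m+1})\le e^{-L}\nu(\mathcal E_m)$. Also
$\nu(\mathcal E_0)\le\mu(R>\tau)$. Therefore
$$
\mu\big(\mathcal E_k\cap\{S\le\theta^p\}\big)\le e^{q}\,\nu(\mathcal E_k)
\le e^{q-Lk}\mu(R>\tau)\le e^{-2q}\mu(R>\tau).
$$

To prove \eqref{eq:good}, it remains to show that $R(\gamma)\le3\tau$ if $\gamma\notin\mathcal E_k$
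and $S(\gamma)\le\theta^p$. When $\T_r$ is defined on a path, it removes two blocks of consecutive
points, each of diameter at most $r$. When it is undefined, the whole path splits into at most two
such blocks: if $i>j$, take $(x_0,\dots,x_{i-1})$ and $(x_i,\dots,x_n)$. The same holds for
$\T_\tau$. So $\gamma$ splits into at most two blocks of diameter at most $\tau$ and at most $2k$
blocks of diameter at most $r$. These blocks are joined by at most $2k+1$ steps, and H\"older's
inequality gives
$$
R(\gamma)\le2\tau+2kr+(2k+1)^{1-1/p}\theta .
$$
Let $h=1+q/L$, so that $k\le3h$ and $h/q\le2$. Then
$2kr\le6Ahq^{-1/p}\theta\le12Ah^{1-1/p}\theta$ and $(2k+1)^{1-1/p}\le7h^{1-1/p}$. Hence
$R(\gamma)\le2\tau+B\theta=3\tau$, as required.

Integrating \eqref{eq:good} against $q\tau^{q-1}d\tau$ yields
$$
3^{-q}\int R^q\,d\mu\le e^{-2q}\int R^q\,d\mu+B^q\int S^{q/p}\,d\mu .
$$
Since $R$ is bounded and $(3/e^2)^q\le1/2$, the last assertion follows.
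\end{proof}

\section{Markov type and its transfer by threshold embeddings}\label{sec:markov}

\subsection{Returning to a fixed time}

\begin{proof}[Proof of Theorems~\ref{thm:equiv}, \ref{thm:burk} and~\ref{thm:quantile}]
Suppose that $X$ is $(A,L)$-confining, and let $q$ and $B$ be as in Proposition~\ref{prop:good}.
Let $Z_s=f(\xi_s)$ be a reversible walk, with transition matrix $P$ and stationary law $\pi$.
We may assume that $\pi>0$. Write $R_n$ and $S_n$ for the values of $R$ and $S$ on
$(\xi_0,\dots,\xi_n)$.

Fix $t\ge1$ and put $\rho=e^{-q/t}$. Let $T$ be independent of the chain, with $\pr(T\ge n)=\rho^n$
for $n\ge0$. The law of $(\xi_0,\dots,\xi_T)$ is $\mu_{Q,a}$, where
$$
Q(x,y)=\rho\sqrt{\pi(x)/\pi(y)}\,P(x,y),\qquad a(x)=\sqrt{(1-\rho)\pi(x)} .
$$
Here $Q$ is a kernel, because it is symmetric and similar to $\rho P$. Since $\pr(T\ge t)=e^{-q}$,
Proposition~\ref{prop:good} gives
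$$
\|R_t\|_q\le e\,\|R_T\|_q\le6eB\,\|S_T^{1/p}\|_q .
$$
Let $J=\lfloor T/t\rfloor+1$. The first $T$ steps are covered by $J$ consecutive blocks of $t$
steps. Conditioning on $J$ and using stationarity and Minkowski's inequality, we get
$\|S_T^{1/p}\|_q\le\|J\|_q\|S_t^{1/p}\|_q$. As $\pr(J\ge n)=e^{-q(n-1)}$, we have
$\|J\|_q\le\sum_{n\ge1}ne^{-(n-1)}<3$. Altogether,
\begin{equation}\label{eq:final}
\|R_t\|_q\le50\,(12A+7)\,(1+q/L)^{1-1/p}\,\|S_t^{1/p}\|_q .
\end{equation}
Together with Lemma~\ref{lem:confine}(i), this is Theorem~\ref{thm:burk}.
Now take $q=p$ and note that $\E S_t=t\,\E\,d(Z_0,Z_1)^p$. Parts (i) and (ii) of
Lemma~\ref{lem:confine} then turn \eqref{eq:final} into Theorems~\ref{thm:equiv}
and~\ref{thm:quantile}, respectively.
\end{proof}

\subsection{Threshold embeddings}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
It is observed in \cite{NPSS06}, for Hilbert targets, that threshold embeddings transfer weak Markov
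type. The argument is general. Let $\{Z_s\}$ be a reversible walk in $X$, let $\tau>0$, and put
$\ell=\|\f_\tau\|_{\Lip}>0$. Since $\{\f_\tau(Z_s)\}$ is a reversible walk in $Y$,
\begin{align*}
\pr\big(d_X(Z_0,Z_t)\ge\tau\big)
&\le\pr\big(d_Y(\f_\tau(Z_0),\f_\tau(Z_t))\ge\ell\tau/K\big)\\
&\le\Big(\frac{KM_p^w(Y)}{\ell\tau}\Big)^p\,t\,\ell^p\,\E\,d_X(Z_0,Z_1)^p .
\end{align*}
So $M_p^w(X)\le KM_p^w(Y)$, and Theorem~\ref{thm:equiv} completes the proof.
\end{proof}

\begin{remark}\label{rem:sharp}\rm
Let $X=\{0,1\}^n$ with the Hamming metric, where $n\ge2$. After $n$ steps, simple random walk has
expected displacement $\frac n2(1-(1-2/n)^n)\ge0.4n$. Hence $M_2(X)\ge0.4\sqrt n$. The identity map
is a $\sqrt n$-threshold embedding into $\ell_2^n$, and $M_2(\ell_2^n)=1$. So the dependence on $K$
in Theorem~\ref{thm:threshold} is optimal.

For Theorem~\ref{thm:burk}, take simple random walk on $\{1,\dots,4t\}\subseteq\R$, holding with
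probability $1/2$ at the two ends, and take $q=t$. With probability at least $2^{-t-1}$, it makes
$t$ steps to the right. The norm on the left of the inequality is thus at least $t/4$, while the
norm on the right is at most $t^{1/p}$. The line has Markov type $p$ for $p\le2$, so the order
$q^{1-1/p}$ is optimal in that range.
\end{remark}

\subsection{Random partitions}

A random partition $\mathcal P$ of a finite metric space is \emph{$(\e,\delta,\Delta)$-padded} if
its parts have diameter at most $\Delta$ and, for each $x$, the closed ball $B(x,\e\Delta)$ lies in
the part $\mathcal P(x)$ containing $x$ with probability at least $\delta$.

\begin{lemma}\label{lem:padded}
If a finite metric space $X$ has an $(\e,\delta,\Delta)$-padded random partition for every
$\Delta>0$, then $M_2^*(X)\le C\e^{-1}\sqrt{\log(2/\delta)}$.
\end{lemma}

\begin{proof}
We use the map of \cite[Theorem 3.2]{DLP13}, which goes back to Rao \cite{Rao99}, but measure it in
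$L_r$ with $r=\max\{2,\log(4/\delta)\}$. It suffices to treat $\tau\le\mathrm{diam}(X)$. Take
$\Delta=\tau/2$, give each part $V$ of $\mathcal P$ an independent uniform bit $\zeta_V$, and set
$$
\f_\tau(x)=\zeta_{\mathcal P(x)}\,d\big(x,X\setminus\mathcal P(x)\big).
$$
Every realization of this function is 1-Lipschitz. If $d(x,y)\ge\tau$, then $x$ and $y$ lie in
different parts, so $|\f_\tau(x)-\f_\tau(y)|\ge\e\Delta$ with probability at least $\delta/4$. Hence
$\|\f_\tau(x)-\f_\tau(y)\|_r\ge\e\tau/(2e)$, and $X$ $(2e/\e)$-threshold-embeds into $L_r$. Now use
Theorem~\ref{thm:threshold} and the bound $M_2(L_r)\le4\sqrt{r-1}$ of \cite[Theorem 1.2]{NPSS06}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
For the first part we may assume that $X$ is finite. Take a maximal set of points at mutual
distances greater than $\Delta/4$. A ball of radius $\Delta$ contains at most $\lambda^3$ of them.
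So they can be colored with $\lambda^3$ colors in such a way that points of one color are more than
$\Delta$ apart. Choose a color uniformly at random, take the closed balls of radius $\Delta/2$
around the points of that color, and add singletons. This partition is
$(1/4,\lambda^{-3},\Delta)$-padded, and Lemma~\ref{lem:padded} applies.

By \cite[Theorem 1]{CF25}, there is a universal $c>0$ such that every finite weighted graph with no
$K_h$ minor has a $(c,h^{-C},\Delta)$-padded random partition for every $\Delta>0$. This gives the
second part. The third follows because a graph of genus $g$ has no $K_h$ minor for some
$h\le C\sqrt g$.

Finally, the cube in Remark~\ref{rem:sharp} is $2^n$-doubling, has no $K_{2^n+1}$ minor, and has
genus at most $4^n$. This proves optimality.
\end{proof}

\section{On non-linear versions of Kwapie\'n's theorem}\label{sec:kwapien}

\subsection{A counterexample in cotype 2}

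Let $\cM$ be the set of finitely supported probability measures on $\N$, with the Kolmogorov metric
$$
\kappa(\mu,\nu)=\max_t\big|\mu([1,t])-\nu([1,t])\big| .
$$
We will embed $\cM$ into a space of cotype 2 so that distances are a very slowly varying function of
$\kappa$. The obstruction to a threshold embedding is Kalton's concentration theorem for interlacing
sets \cite{Kalton07}. We include a proof of the form that we need.

\begin{lemma}[Kalton]\label{lem:kalton}
If $Y$ is reflexive and $\psi:\cM\to Y$ is bounded and uniformly continuous, then
$\inf\{\|\psi(\mu)-\psi(\nu)\|:\kappa(\mu,\nu)=1\}=0$.
\end{lemma}

\begin{proof}
Given $\eta>0$, choose $k$ so that $\kappa(\mu,\nu)\le1/k$ implies $\|\psi(\mu)-\psi(\nu)\|\le\eta$.
For $\mathbf n\in\N^k$, put $F_k(\mathbf n)=\psi(\frac1k\sum_i\delta_{n_i})$. All limits below are
along a fixed free ultrafilter on $\N$. Let $F_{i-1}(n_1,\dots,n_{i-1})$ be the weak limit of
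$F_i(n_1,\dots,n_i)$ in $n_i$, and let $y=F_0$. Choose a functional $g_k(\mathbf n)$ of norm 1 that
norms $F_k(\mathbf n)-y$. Define $g_{k-1},\dots,g_0$ by successive weak$^*$ limits, and put
$g_{-1}=0$. Then
$$
\langle g_k(\mathbf n),F_k(\mathbf m)-y\rangle=\sum_{i=0}^k\sum_{j=1}^k
\big\langle(g_i-g_{i-1})(\mathbf n),(F_j-F_{j-1})(\mathbf m)\big\rangle .
$$
Apply $\lim_{n_1}\lim_{m_1}\cdots\lim_{n_k}\lim_{m_k}$. The innermost variable on which the $(i,j)$
term depends is $n_i$ or $m_j$, and the limit in that variable is zero. So the left side has iterated
limit zero.

If $n_1<m_1<\dots<n_k<m_k$, the two empirical measures are at distance $1/k$, and hence
$\|F_k(\mathbf n)-y\|\le\eta+\langle g_k(\mathbf n),F_k(\mathbf m)-y\rangle$. It follows that
$\lim_{n_1}\cdots\lim_{n_k}\|F_k(\mathbf n)-y\|\le\eta$. We can thus find two increasing tuples, one
entirely to the right of the other, on which $F_k$ is within $2\eta$ of $y$. Their empirical
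measures are at distance 1.
\end{proof}

Let $\mathcal W$ be the set of non-decreasing functions $w:\N\to[0,1]$. For $x,y\in\N^n$, put
$$
\rho_w(x,y)=\frac1n\sum_{i=1}^n|w(x_i)-w(y_i)|\in[0,1].
$$
By monotonicity, $\rho_w$ is an affine function of $w\in\mathcal W$. The next lemma is Kolmogorov's
chaining argument.

\begin{lemma}\label{lem:chain}
For $n\ge1$ and $0<\beta\le1$ there is $\Gamma(n,\beta)<\infty$ with the following property. Let
$w\in\mathcal W$, and let finitely many functions $v_j:\N^n\to\R$ satisfy
$\sum_j(v_j(x)-v_j(y))^2\le r^2\rho_w(x,y)^{2\beta}$ for all $x,y$. Then $v=\sum_j\sigma_jv_j$
satisfies $|v(x)-v(y)|\le\Theta\,\rho_w(x,y)^{\beta/2}$ for all $x,y$, where $\Theta$ is a random
variable with $\|\Theta\|_2\le\Gamma(n,\beta)\,r$.
\end{lemma}

\begin{proof}
Cutting $[0,1]^n$ into cubes of side $2^{-m}$ gives a $2^{-m}$-net $U_m$ of $(\N^n,\rho_w)$ with at
most $2^{mn}$ points. Let $\Theta_m$ be the maximum of $|v(x)-v(y)|$ over $x,y\in U_m\cup U_{m+1}$
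with $\rho_w(x,y)\le3\cdot2^{-m}$. The sub-Gaussian tail bound for Rademacher sums gives
$\|\Theta_m\|_2\le Cr\sqrt{n(m+1)}\,2^{-m\beta}$.

If $2^{-m-1}<\rho_w(x,y)\le2^{-m}$, approximate $x$ and $y$ by points of $U_m,U_{m+1},\dots$ to get
$|v(x)-v(y)|\le3\sum_{l\ge m}\Theta_l$. If $\rho_w(x,y)=0$, then $v(x)=v(y)$. So we may take
$\Theta=6\sum_{l\ge0}2^{l\beta/2}\Theta_l$.
\end{proof}

The norms in the next lemma resemble the interpolated variation norms of Pisier and Xu \cite{PX87},
and their cotype is estimated with a classical Riesz product. What matters is that the cotype
constant does not depend on $\e$.

\begin{lemma}\label{lem:block}
For each $\e\in(0,1]$ there are a Banach space $E$ with $C_2(E)\le6$ and a uniformly continuous map
$\phi$ from $\cM$ to the unit ball of $E$ such that $\|\phi(\mu)-\phi(\nu)\|\ge1/2$ whenever
$\kappa(\mu,\nu)\ge\e$.
\end{lemma}

\begin{proof}
Fix an integer $n\ge4/\e^2$. For $k\ge1$ let $\beta_k=2^{-k}$, and define $r_1=2\sqrt n$ and
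$r_{k+1}=(1+\Gamma(n,\beta_k))r_k$. Let $\mathcal H_k$ consist of the functions $h:\N^n\to[-1,1]$ for
which some $w\in\mathcal W$ satisfies
$$
|h(x)-h(y)|\le r_k\,\rho_w(x,y)^{\beta_k}\qquad(x,y\in\N^n).
$$
For a finitely supported signed measure $\xi$ on $\N^n$, set
$$
\|\xi\|_{(k)}=\sup_{h\in\mathcal H_k}\langle\xi,h\rangle,\qquad
\|\xi\|^2=\sum_{k\ge1}4^{-k}\|\xi\|_{(k)}^2 .
$$
These are seminorms, bounded by the total variation norm. Let $E$ be the Banach space obtained from
$\|\cdot\|$ by factoring out null vectors and completing. Put $\phi(\mu)=\mu^{\otimes n}$.

\smallskip\noindent\emph{Cotype.}
Fix $k$ and finitely many measures $\xi_j$. Take $h_j\in\mathcal H_k$, with witnesses
$w_j\in\mathcal W$, and numbers $\alpha_j\ge0$ with $\sum_j\alpha_j^2=1$. Let
$w=\sum_j\alpha_j^2w_j\in\mathcal W$. By concavity,
\begin{equation}\label{eq:jensen}
\sum_j\alpha_j^2\rho_{w_j}^s\le\rho_w^s\qquad(0<s\le1).
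\end{equation}
Consider the random function $H=\mathrm{Im}\prod_j(1+i\sigma_j\alpha_jh_j)$, which satisfies
$\E[\sigma_jH]=\alpha_jh_j$. In polar form $H=e^u\sin v$, where
$$
u=\frac12\sum_j\log(1+\alpha_j^2h_j^2)\in[0,\tfrac12],\qquad
v=\sum_j\sigma_j\arctan(\alpha_jh_j).
$$
By \eqref{eq:jensen} with $s=\beta_k$,
$$
|u(x)-u(y)|\le\sum_j\alpha_j^2|h_j(x)-h_j(y)|\le r_k\,\rho_w(x,y)^{\beta_k}.
$$
By \eqref{eq:jensen} with $s=2\beta_k$, Lemma~\ref{lem:chain} applies to $v$ with $r=r_k$ and
$\beta=\beta_k$. Therefore $|H|\le2$ and
$$
|H(x)-H(y)|\le2(r_k+\Theta)\,\rho_w(x,y)^{\beta_{k+1}},\qquad\|r_k+\Theta\|_2\le r_{k+1}.
$$
Let $\Lambda=\max\{1,(r_k+\Theta)/r_{k+1}\}$. Then $H/(2\Lambda)\in\mathcal H_{k+1}$ and
$\E\Lambda^2\le2$, so
$$
\sum_j\alpha_j\langle\xi_j,h_j\rangle=\E\Big\langle\sum_j\sigma_j\xi_j,H\Big\rangle
\le\Big(8\,\E\Big\|\sum_j\sigma_j\xi_j\Big\|_{(k+1)}^2\Big)^{1/2}.
$$
Taking the supremum over the $h_j$ and $\alpha_j$ gives
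$\sum_j\|\xi_j\|_{(k)}^2\le8\,\E\|\sum_j\sigma_j\xi_j\|_{(k+1)}^2$. Multiply by $4^{-k}$ and sum over
$k$ to obtain $C_2(E)^2\le32$.

\smallskip\noindent\emph{Uniform continuity.}
Couple $x\sim\mu^{\otimes n}$ and $y\sim\nu^{\otimes n}$ by using the monotone coupling in each
coordinate. For every $w\in\mathcal W$,
$$
\E\,\rho_w(x,y)=\sum_t\big(w(t+1)-w(t)\big)\big|\mu([1,t])-\nu([1,t])\big|\le\kappa(\mu,\nu).
$$
Hence $\|\phi(\mu)-\phi(\nu)\|_{(k)}\le\min\{2,r_k\kappa(\mu,\nu)^{\beta_k}\}$ for every $k$, and
$\phi$ is uniformly continuous by dominated convergence.

\smallskip\noindent\emph{Separation.}
If $\kappa(\mu,\nu)\ge\e$, then after exchanging $\mu$ and $\nu$ if necessary, some
$w=\mathbf 1_{(t,\infty)}$ has $\langle\mu,w\rangle-\langle\nu,w\rangle\ge\e$. Let $h(x)=1$ if
$\frac1n\sum_iw(x_i)>\frac12\langle\mu+\nu,w\rangle$, and $h(x)=-1$ otherwise. If $h(x)\ne h(y)$,
then $\rho_w(x,y)\ge1/n$, so $h\in\mathcal H_1$. By Chebyshev's inequality, both
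$\mu^{\otimes n}(h=-1)$ and $\nu^{\otimes n}(h=1)$ are at most $1/(n\e^2)\le1/4$. Thus
$\|\phi(\mu)-\phi(\nu)\|_{(1)}\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Start with $\e_1=1$. Given $\e_j$, let $E_j$ and $\phi_j$ come from Lemma~\ref{lem:block}. Choose
$0<\e_{j+1}\le2^{-j}\e_j$ so small that $\kappa(\mu,\nu)<\e_{j+1}$ implies
$\|\phi_i(\mu)-\phi_i(\nu)\|\le2^{-j}$ for all $i\le j$. Let $E$ be the $\ell_2$-sum of the $E_j$, so
that $C_2(E)\le6$. Define
$$
\Phi(\mu)=\big(2^{-j}\phi_j(\mu)\big)_{j\ge1},\qquad X=\Phi(\cM).
$$
For $\mu\ne\nu$, let $J=J(\mu,\nu)$ be the least $j$ with $\kappa(\mu,\nu)\ge\e_j$. Then
\begin{equation}\label{eq:slow}
2^{-J-1}\le\|\Phi(\mu)-\Phi(\nu)\|\le\sum_{i<J}2^{-i}2^{1-J}+\sum_{i\ge J}2^{1-i}\le6\cdot2^{-J}.
\end{equation}

Let $\mu_0,\dots,\mu_t\in\cM$, with $\mu_0\ne\mu_t$ and consecutive terms distinct. Put
$J=J(\mu_0,\mu_t)$ and $J_s=J(\mu_{s-1},\mu_s)$. We claim that
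$$
2^{-pJ}\le c_p\sum_{s=1}^t2^{-pJ_s},\qquad\text{where }c_p=\sup_{m\ge0}2^{p(m+1)-m(m+1)/2}<\infty .
$$
This is clear if some $J_s\le J$. Otherwise $m_s=J_s-J-1\ge0$ for all $s$, and
$$
\e_J\le\sum_s\kappa(\mu_{s-1},\mu_s)\le\sum_s\e_{J+m_s}\le\e_J\sum_s2^{-m_s(m_s+1)/2}
\le\e_J\,c_p\sum_s2^{-p(J_s-J)},
$$
which proves the claim. By \eqref{eq:slow}, all $z_0,\dots,z_t\in X$ therefore satisfy
$\|z_0-z_t\|^p\le12^pc_p\sum_s\|z_{s-1}-z_s\|^p$. So $X$ has Markov type $p$ for every $p<\infty$.

Suppose that $\{\f_\tau\}$ is a $K$-threshold embedding of $X$ into a reflexive space. By
\eqref{eq:slow}, the map $\psi=\f_{1/4}\circ\Phi$ is bounded and uniformly continuous, and
$\kappa(\mu,\nu)=1$ implies $\|\psi(\mu)-\psi(\nu)\|\ge\|\f_{1/4}\|_{\Lip}/(4K)>0$. This contradicts
Lemma~\ref{lem:kalton}.
\end{proof}

\subsection{Metric cotype}

In this subsection $\epsilon$ is uniform on $\{-1,0,1\}^n$. Following \cite{MN08}, $X$ has
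\emph{metric cotype 2} if there is $\Gamma<\infty$ such that for every $n$ there is an even $m$ for
which all $f:\Z_m^n\to X$ satisfy
\begin{equation}\label{eq:cotype}
\sum_{j=1}^n\E_x\,d\big(f(x+\tfrac m2e_j),f(x)\big)^2
\le\Gamma^2m^2\,\E_{x,\epsilon}\,d\big(f(x+\epsilon),f(x)\big)^2 ,
\end{equation}
with $x$ uniform on $\Z_m^n$.

Let $X$ threshold-embed into Hilbert space. Then $(X,\sqrt d)$ has a bi-Lipschitz embedding into
Hilbert space, by Assouad's construction \cite[Lemma 5.2]{DLP13}. So there are a Hilbert-valued map
$\Psi$ and a number $A\ge1$ with
$$
d(x,y)\le\|\Psi(x)-\Psi(y)\|^2\le A\,d(x,y)\qquad(x,y\in X).
$$
This is the only property of $X$ that we use. Let $\omega_L$ be the probability measure on $\Z^n$
proportional to $e^{-\|y\|_1/L}$. For bounded $f:\Z^n\to X$, write
$$
\delta_v(x)=d\big(f(x+v),f(x)\big),\qquad\bar\delta_v(x)=\sum_y\omega_L(y)\,\delta_v(x+y).
$$
The proof of the next lemma uses averaging in the manner of Aharoni, Maurey, and Mityagin
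\cite{AMM85}.

\begin{lemma}\label{lem:local}
For each $n$ there is an integer $L\ge1$ such that every bounded $f:\Z^n\to X$ satisfies
$$
\Big(\sum_{j=1}^n\bar\delta_{Le_j}(0)^2\Big)^{1/2}\le9AL\;\E_\epsilon\,\bar\delta_\epsilon(0).
$$
\end{lemma}

\begin{proof}
Suppose not, and let $f_k$ be a counterexample for $L=L_k=k!$. It is non-constant, so
$c_k=\E_\epsilon\bar\delta_\epsilon(0)>0$. Put
$$
\psi_k(v)=\frac{\bar\delta_v(0)}{c_k},\qquad
\chi_k(v)=\frac1{c_k}\sum_y\omega_{L_k}(y)\,\big\|\Psi(f_k(y+v))-\Psi(f_k(y))\big\|^2 .
$$
Translation by $u$ changes $\omega_L$ by a factor between $e^{-\|u\|_1/L}$ and $e^{\|u\|_1/L}$. Hence
\begin{equation}\label{eq:subadd}
\psi_k(u+v)\le\psi_k(u)+e^{\|u\|_1/L_k}\psi_k(v).
\end{equation}
Since $\psi_k(\pm e_j)\le3^n$ and $\psi_k\le\chi_k\le A\psi_k$, we may pass to a subsequence along
which $\psi_k\to\psi$ and $\chi_k\to\chi$ pointwise. Then $\psi$ is subadditive,
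$\E\psi(\epsilon)=1$, and $\psi\le\chi\le A\psi$. Also, $\chi(u-v)$ is the limit of
$$
\frac1{c_k}\sum_y\omega_{L_k}(y)\,\big\|\Psi(f_k(y+u))-\Psi(f_k(y+v))\big\|^2 ,
$$
so $\chi$ is even and conditionally negative definite.

Let $\tilde\chi(v)$ be the average of the bounded function $\ell\mapsto\chi(\ell v)/\ell$ with
respect to an invariant mean on the multiplicative semigroup $\N$. Then $\tilde\chi$ is even,
conditionally negative definite and homogeneous of degree 1, and
$$
\inf_{\ell\ge1}\psi(\ell v)/\ell\le\tilde\chi(v)\le A\psi(v).
$$
It extends by homogeneity to $\mathbb Q^n$. Because $\sqrt{\tilde\chi}$ is subadditive and
$\tilde\chi(v)\le3^nA\|v\|_1$, it extends further by continuity to $\R^n$. By Schoenberg's theorem,
$e^{-\tilde\chi}$ is the characteristic function of a symmetric 1-stable law. Hence
$\tilde\chi(v)=\int|\langle\theta,v\rangle|\,d\nu(\theta)$ for a finite measure $\nu$ on the unit
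sphere \cite[\S2.4]{ST94}. Khintchine's inequality gives
$\E|\langle\theta,\epsilon\rangle|\ge\|\theta\|_2/3$, and so
$$
\Big(\sum_j\tilde\chi(e_j)^2\Big)^{1/2}\le\int\|\theta\|_2\,d\nu(\theta)
\le3\,\E\tilde\chi(\epsilon)\le3A .
$$
On the other hand, \eqref{eq:subadd} gives $\psi_k(L_ke_j)/L_k\le e\,\psi_k(\ell e_j)/\ell$ whenever
$\ell\le k$. Thus $\limsup_k\psi_k(L_ke_j)/L_k\le e\,\tilde\chi(e_j)$. Since $3e<9$, this contradicts
the choice of $f_k$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cotype}]
Fix $n$, take $L$ from Lemma~\ref{lem:local}, and let $m$ be a multiple of $2L$. Regard
$f:\Z_m^n\to X$ as a periodic function on $\Z^n$. Norms are in $L_2$ of the uniform probability on
$\Z_m^n$, and we put $s^2=\E_\epsilon\|\delta_\epsilon\|^2$. Applying Lemma~\ref{lem:local} to all
translates of $f$ and using Jensen's inequality, we get
$$
\sum_j\|\bar\delta_{Le_j}\|^2\le(9ALs)^2 .
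$$
Let $V=\frac m2e_j$. The triangle inequality gives
$\delta_V(x)\le\delta_V(x+y)+\delta_y(x)+\delta_y(x+V)$ and $\|\delta_y\|\le3^{n/2}\|y\|_1s$.
Averaging over $y\sim\omega_L$, we find $c=c(n,L)$ with
$$
\|\delta_V\|\le\|\bar\delta_V\|+cs\le\frac m{2L}\|\bar\delta_{Le_j}\|+cs .
$$
So the left side of \eqref{eq:cotype} is at most $(\frac92Am+c\sqrt n)^2s^2$. Once $m$ is large in
terms of $n$ and $L$, this is \eqref{eq:cotype} with $\Gamma=5A$.
\end{proof}

\end{document}
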